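# Which groups are Lascar groups?

Claude

*Autonomous unpublished manuscript*

**Abstract.** Hrushovski proved that the Lascar group of a complete theory T is a quotient of a canonical compact group by a compactly generated normal subgroup. We strengthen this theorem and prove its converse. The canonical group has weight at most |T|. It determines the topology of the Lascar group, the Lascar distance up to absolute constants and, for countable T, the Borel cardinality. Conversely, every quotient of a compact group by a compactly generated normal subgroup arises in this strong sense, even from an NIP theory. As an application, an essentially countable Lascar equivalence relation on a Kim–Pillay type is Borel reducible to E₀. This refutes a conjecture of Krupiński, Pillay and Solecki.

## 1. Introduction

Theories are complete and may be many-sorted, and |T| ≥ ℵ₀. "Compact" includes Hausdorff; otherwise we say "quasi-compact".

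### Previous results

Krupiński, Pillay and Rzepecki [KPR] showed that the Lascar group Gal(T) is a quotient of a compact group. There are two main refinements.

* The main theorem of Hrushovski [H1, Theorem 1.1] attaches to T a canonical structure, its *core*. A canonical compact quotient 𝒢 of the automorphism group of the core maps onto Gal(T), with compactly generated kernel. In [H2] this is refined to a quasi-homomorphism from automorphism groups of models to 𝒢.
* For countable T, Krupiński and Rzepecki [KR] present Gal(T) as a compact metrizable group modulo a σ-compact normal subgroup. They prove that the presentation preserves Borel cardinality when T is NIP. They ask whether the group can be chosen canonically in that case.

In the other direction, every compact group is a Lascar group (Bouscaren, Lascar and Pillay; see [Z]). The non-Hausdorff examples I know of belong to particular families, beginning with [CLPZ].

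Krupiński, Pillay and Solecki [KPS] realized the Borel cardinalities E₀ and ℓ^∞ by Lascar equivalence E_L on a Kim–Pillay (KP) class. They conjectured that every non-smooth K_σ equivalence relation is realized in this way [KPS, Conjecture 2]. Whether any third non-smooth value occurs is recorded as open in [KR].

### Statement of the results

Work in a monster model ℭ of T. Write Θ(a,b) if a and b have the same type over some model. Let d be the path metric of Θ, the *Lascar distance*. Thus E_L is the relation d < ∞.

Let M be a model of size at most |T|, enumerated by m, and write [a] = tp(a/M). For types p, q over M, write p ∼ q if some realizations of them satisfy Θ. We denote the path metric of ∼ by d as well. The relations d(p,q) ≤ n are closed, and

$$d([a],[b])\le d(a,b)\le 2d([a],[b])+1. \tag{1}$$

Let X be the compact space {[σm] : σ ∈ Aut(ℭ)}. Sending [σm] to the class of σ identifies X/E_L with Gal(T). This identification defines the topology of Gal(T) and, for countable T, its Borel cardinality [CLPZ, KPS].

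A *compact pair* (K,C) consists of a compact group K and a compact conjugation-invariant set C with 1 ∈ C = C⁻¹. Put |g| = min{n : g ∈ Cⁿ}, which is ∞ outside ⟨C⟩.

**Definition.** The pair (K,C) *presents* T (over M) if there is a closed set Z ⊆ X × K, projecting onto both factors, with the following two properties.

1. For all (p,g), (q,h) ∈ Z,
$$d(p,q)\le 30(|g^{-1}h|+1),\qquad |g^{-1}h|\le 30(d(p,q)+1).$$
2. The resulting bijection Gal(T) → K/⟨C⟩ is a group isomorphism.

Such an isomorphism is a homeomorphism, and in the metrizable case it preserves Borel cardinality (Lemma 2.1).

**Theorem A.** For every T, Hrushovski's group 𝒢 = Aut(Core(T))/𝔤 has weight at most |T|. There is a set C ⊆ 𝒢, depending only on T, such that (𝒢,C) is a compact pair presenting T over every model of size at most |T|.

In particular, the Borel-cardinality theorem of [KR] holds without NIP and with a canonical group.

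**Theorem B.** Every compact pair (K,C) presents an NIP theory of size at most weight(K) + ℵ₀.

Together these turn Hrushovski's theorem into a characterization.

**Corollary 1.** For an infinite cardinal κ and a topological group Γ, the following are equivalent.

1. Γ ≅ Gal(T) for some T with |T| ≤ κ.
2. Γ ≅ Gal(T) for some NIP theory T with |T| ≤ κ.
3. Γ ≅ K/N, where K is compact of weight at most κ and N is a normal subgroup generated by a compact set.

For κ = ℵ₀, "generated by a compact set" may be replaced by "σ-compact".

**Corollary 2.** The Borel cardinalities of Lascar groups of countable theories are exactly those of the quotients K/N, with K compact metrizable and N σ-compact and normal. For every F_σ ideal ℐ on ℕ containing the finite sets, equality modulo ℐ is Borel bireducible with E_L on a single KP class of a countable NIP theory.

For example, E₁ and the summable-ideal relation E₂ occur. These lie strictly between E₀ and ℓ^∞ (see [Ka]), so the question recorded in [KR] has a positive answer. The conjecture of [KPS] nevertheless fails. Call an equivalence relation *essentially countable* if it is Borel reducible to a Borel equivalence relation with countable classes.

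**Theorem C.** Let T be countable and let a be a countable tuple. If E_L on the KP class of a is essentially countable, then E_L on tp(a) is Borel reducible to E₀. Consequently Conjecture 2 of [KPS] is false.

## 2. Preliminaries

For a finite set Δ of formulas φ(x,z) and a consistent formula α(z), put

$$\theta_{\Delta,\alpha}(x,x')=\exists z\Big(\alpha(z)\wedge\bigwedge_{\varphi\in\Delta}(\varphi(x,z)\leftrightarrow\varphi(x',z))\Big).$$

Any two of these formulas are implied by a third. By compactness, Θ is their conjunction. Moreover, Θ(a,b) holds exactly when a and b have the same type over some conjugate of M.

For H ≤ K, let E(K,H) be the equivalence relation gH = hH on K.

**Lemma 2.1.** Suppose that (K,C) presents T via Z, and let N = ⟨C⟩.

(a) The isomorphism Gal(T) → K/N is a homeomorphism.

(b) Suppose that T is countable and K is metrizable. Let a be a subtuple of m, and let E be a bounded invariant equivalence relation on tp(a), viewed on types over M. Let H ≤ K be the preimage of the stabilizer of a/E in Gal(T). Then E is Borel bireducible with E(K,H). If E = E_L, its restriction to the KP class of a is Borel bireducible with E(N̄H,H).

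*Proof.* (a) Both projections of Z are continuous surjections between compact spaces, hence quotient maps.

(b) The space Z maps continuously onto K, and onto the space of types over M extending tp(a). The relations E(K,H) and E have the same pullback to Z. Continuous surjections between compact metrizable spaces have Borel sections, so the three relations are bireducible.

The KP class of a, modulo E_L, is the orbit of a/E_L under the closure of the identity in Gal(T) [CLPZ]. By (a), that closure is N̄/N. So the KP class and N̄H have the same preimage in Z. This preimage is closed, and the same argument applies to it. ∎

## 3. Proof of Theorem A

### The core

We recall the construction of [H1, §§2–4 and Appendix C]. We may assume that T eliminates quantifiers.

Let S be the many-sorted structure whose sorts are the local type spaces S_Δ(M), for finite Δ, and their finite products. Its basic relations on (p₁,…,pₙ) say that there is no b ∈ α(M) with φ_k(x_k,b) ∈ p_k for all k. Here each φ_k is a formula of the relevant Δ, or the negation of one. These relations are closed in the Stone topology. Hence so are all positive primitive (pp) definable relations.

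We use the following results of [H1].

**(H1)** There are a substructure J ⊆ S and a homomorphism r: S → J which is the identity on J, such that every endomorphism of J is an automorphism. Up to isomorphism, J does not depend on M. It is the core of T.

**(H2)** Give each sort of J the *pp topology*, whose subbasic closed sets are the sets pp-definable with parameters. Give G = Aut(J) the topology with subbasic closed sets {g : ψ(ga,b)}, where ψ is pp and a, b are finite tuples from J. Then G is quasi-compact. The set 𝔤 of those g such that gU ∩ U ≠ ∅ for every nonempty open subset U of every sort is a closed normal subgroup. The quotient 𝒢 = G/𝔤 is a compact topological group.

We write ḡ for the image of g in 𝒢.

The core is *pp-homogeneous*: if a, b are possibly infinite tuples from J and every pp formula true of a is true of b, then some element of G sends a to b. Indeed, by compactness of the sorts of S, the map a ↦ b extends to a homomorphism J → S, which we can compose with r.

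A complete type over M, in any small tuple x of variables, is a coherent family of local types. Coherence is expressed by basic relations. Thus endomorphisms of S act on each S_x(M). They commute with restriction and renaming of variables, and they preserve the restriction of a type to ∅. Put J_x = r(S_x(M)). An element g ∈ G acts on J_x through the endomorphism gr.

### Comparing G with Aut(ℭ)

Lemmas 3.1(b) and 3.2(b) are from [H1, §4], and the coheir construction below is Hrushovski's duality from [H1, §3]. The estimates are in the spirit of [H2]. We include all proofs.

**Lemma 3.1.**

(a) Endomorphisms of S do not increase d.

(b) p ∼ rp for every p.

(c) For every endomorphism f of S there is σ ∈ Aut(ℭ) such that f[a] ∼ [σa] for all a. For every σ there is such an f.

*Proof.* (a) Suppose that w(x,x′) extends p(x) ∪ q(x′) ∪ Θ. Then fw extends fp(x) ∪ fq(x′) ∪ Θ.

(b) Let w extend p(x) ∪ rp(x′). Both coordinate restrictions of rw equal rp, so rw contains Θ. Hence w contains Θ.

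(c) Choose σ with f[m] = [σm]. Given a, the type f[m,a] has a realization of the form (σm,a′). We have (σm,a′) ≡ (m,a) ≡ (σm,σa). So a′ and σa have the same type over σM, and f[a] = [a′] ∼ [σa].

Conversely, given σ, it now suffices to find f with f[m] = [σm]. Extend [σ⁻¹m] to a global type q(y) finitely satisfiable in M. Define

$$\varphi(x,m)\in f(p)\iff\varphi(a,y)\in q\qquad(a\models p).$$

By finite satisfiability, this is independent of a, also when p is a local type. Since q extends tp(m), the set f(p) is a type. Finite satisfiability also shows that f preserves the basic relations. Finally, φ(x,m) ∈ f[m] if and only if φ(m,σ⁻¹m) holds. Thus f[m] = [σm]. ∎

For g ∈ G, let ‖g‖ be the supremum of d(p,gp) over all x and all p ∈ J_x. By Lemma 3.1(a), G acts by isometries. So ‖·‖ is subadditive, symmetric and conjugation-invariant.

**Lemma 3.2.**

(a) Let p ∈ J_x. If g_i → g in G and g_i p → p′ in the Stone topology, then p′ ∼ gp.

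(b) If g ∈ 𝔤, then ‖g‖ ≤ 2.

*Proof.* Fix θ = θ_{Δ,α}. For p ∈ J_x, let U(p) be the set of Δ-types in J that agree with p on all the formulas φ(x,b), φ ∈ Δ, for some b ∈ α(M).

The complement of U(p) is a finite conjunction of basic relations with parameter p|Δ, one for each choice of truth values. Hence U(p) is pp-open. It contains p|Δ, and gU(p) = U(gp). If q ∈ U(p), then any realizations of p and q satisfy θ.

(a) Eventually (g_i p)|Δ ∈ U(gp). Passing to the limit, p′(x) ∪ gp(x′) ∪ {θ} is consistent. This holds for every θ, so p′ ∼ gp.

(b) Fix realizations a, b of p, gp. Since U(p) meets U(gp), there is e with θ(a,e) ∧ θ(e,b). This holds for every θ, so d(a,b) ≤ 2 by compactness. ∎

Let C₀ = {g : ‖g‖ ≤ 7}, and let C be the closure of its image in 𝒢. Then (𝒢,C) is a compact pair.

The pair depends only on T. Indeed, applying r shows that ∼-paths between elements of J_x can be taken in J_x, and that their edges have witnesses in J_{xx′}. So ‖·‖ is determined by the structure J.

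Suppose that ḡ ∈ C. By quasi-compactness, some g′ ∈ g𝔤 is a limit of a net in C₀. Lemma 3.2(a) gives ‖g′‖ ≤ 8, and Lemma 3.2(b) then gives ‖g‖ ≤ 10. Consequently

$$\|g\|\le 10|\bar g|+2\qquad(g\in G). \tag{2}$$

Write g ≈ σ if d(gr[a],[σa]) ≤ 3 for all a. Every g is related to some σ, by Lemma 3.1(c) applied to gr. Every σ is related to some g: take f as in Lemma 3.1(c) and put g = rf|J, so that

$$gr[a]=rfr[a]\sim fr[a]\sim f[a]\sim[\sigma a].$$

Next we show that

$$g\approx\sigma,\ h\approx\tau\quad\Longrightarrow\quad|\bar g^{-1}\bar h|\le d(\sigma m,\tau m)+1. \tag{3}$$

If d(σm,τm) = n, then σ⁻¹τ is a product of n+1 automorphisms, each fixing a model pointwise. So there are σ = σ₀,…,σ_{n+1} = τ with Θ(σ_j a,σ_{j+1}a) for all a. Choose g_j ≈ σ_j with g₀ = g and g_{n+1} = h. For p ∈ J_x we have d(g_j p,g_{j+1}p) ≤ 3+1+3. Hence g_j⁻¹g_{j+1} ∈ C₀, which proves (3).

### The presentation

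Put p₀ = r[m]. Let Z be the closure of {([σm],ḡ) : g ≈ σ} in X × 𝒢. It projects onto both factors.

If (p,k) ∈ Z, then k has a lift g ∈ G with d(p,gp₀) ≤ 4. To see this, take an approximating net ([σ_i m],ḡ_i). Pass to a subnet along which g_i → g in G and g_i p₀ → p′ in X. Then ḡ = k, d(p,p′) ≤ 3 and p′ ∼ gp₀.

Now let (p,k), (q,l) ∈ Z, with such lifts g, h. By (2),

$$d(p,q)\le 8+\|g^{-1}h\|\le 10|k^{-1}l|+10.$$

Choose σ, τ with g ≈ σ and h ≈ τ. Then d([σm],[τm]) ≤ d(p,q)+14. By (1) and (3),

$$|k^{-1}l|\le 2d(p,q)+30.$$

Finally, whenever g ≈ σ and h ≈ τ, the type ghp₀ is within distance 3 of gr[τm], and so within distance 6 of [στm]. Thus the induced bijection respects products, and (𝒢,C) presents T.

### The weight

On each sort of J, the pp topology is coarser than the Stone topology, because r shows that pp-definable subsets of J are traces of pp-definable subsets of S. The Stone topology has weight at most |T|. So there is D ⊆ J of size at most |T| which is pp-dense in every sort. The pointwise stabilizer G_D lies in 𝔤.

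Let ℱ be the family of closed sets {h ∈ G : ψ(hb,b)}, with ψ pp and b a finite tuple from D. It is closed under finite intersections and has size at most |T|.

Fix g ∉ 𝔤. Suppose that h belongs to every member of ℱ containing g. By pp-homogeneity, some u ∈ G sends the tuple (gD,D) to (hD,D). Then h ∈ G_D g G_D, so h ∉ 𝔤. By quasi-compactness, some member of ℱ contains g and misses 𝔤.

It follows that 𝒢∖{1} is a union of at most |T| compact sets. As 𝒢 is compact, the identity has a neighbourhood basis of size at most |T|. Finitely many translates of each neighbourhood cover 𝒢, so 𝒢 has weight at most |T|. This proves Theorem A. ∎

## 4. Proof of Theorem B

We construct a dense tree with a K-valued parallel transport. The transport around a triangle is determined, up to conjugacy, by a label at the centre of the triangle. On a type-definable part of the tree, these labels range over C.

Colouring the directions at branch points, and evaluating a cocycle at the centre of a triple, are ideas from work on dendrites by Duchesne, Monod and Wesolek [DM, DMW]. Coding compact groups in a real closed field follows the realization of compact groups in [Z].

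### 4.1. Semialgebraic data

Fix (K,C), and let κ = weight(K) + ℵ₀. There are a set I of size at most κ, representations π_i: K → O(n_i) for i ∈ I, and closed semialgebraic sets D_i of matrices, such that:

* the π_i separate points;
* the interior of D_i contains π_i(C);
* C = ⋂ π_i⁻¹(D_i).

Indeed, the Peter–Weyl theorem gives a separating family of at most κ representations closed under finite direct sums. For g ∉ C, compactness gives a member π with π(g) ∉ π(C). Now list each π countably often, letting D_i run through the finite unions of closed rational balls whose interiors cover π(C).

For finite s ⊆ I, let K_s be the image of K in ∏_{i∈s} O(n_i). Compact linear groups are real algebraic. Choose a real closed field R₀ ⊆ ℝ of size at most κ over which all the K_s are defined. For t ⊆ s, the projection K_s(R) → K_t(R) is onto for any real closed field of definition R, by transfer.

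### 4.2. Finite trees

An *s-tree over R* is a finite nonempty graph-theoretic tree A with the following data.

**Ports.** Each vertex has three ports, 0, 1 and 2. Each edge is attached to a port at each of its ends, and no port carries two edges. A port carrying no edge is *free*. For u ≠ v, let δ(u,v) be the port by which the path from u to v leaves u.

**Labels.** Each vertex v has a label ℓ(v) ∈ K_s(R). Each oriented edge has a label c(u,v) = c(v,u)⁻¹ ∈ K_s(R). Their coordinates are denoted ℓ_i and c_i.

**Marks.** For each i ∈ s, some ports are *i-marked*. Let A_i be the set of vertices having an i-marked port. We require:

* **(M1)** A_i is connected. For each edge uv, the port δ(u,v) of u is i-marked if and only if u,v ∈ A_i.
* **(M2)** Some port is i-marked for all i ∈ s.
* **(M3)** If all three ports of v are i-marked, then ℓ_i(v) ∈ D_i.

The *shape* of A is the tree with its ports and marks, but without its labels.

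Put ω_v(1,2) = ℓ(v) and ω_v(2,1) = ℓ(v)⁻¹, and put ω_v(e,e′) = 1 for other pairs of ports. Extend c to all pairs of vertices by c(v,v) = 1 and

$$c(u,w)=c(u,v)\,\omega_v(\delta(v,u),\delta(v,w))\,c(v,w) \tag{4}$$

whenever v lies strictly between u and w. This is just multiplication along the path, and c(w,u) = c(u,w)⁻¹.

Let med(x,y,z) be the median of three vertices. Let γ_i(x) be the vertex of A_i nearest to x. A nonempty subset is *closed* if it is closed under med and all the γ_i.

An *insertion at port e of u* adds a vertex b adjacent to u through e. If e carried an edge uv, then b subdivides that edge; otherwise b is a leaf. The data at b are chosen as follows.

* The ports of b that carry edges are arbitrary.
* If e is i-marked, the occupied ports of b are i-marked, and the free ones may be i-marked or not. If e is not i-marked, no port of b is.
* The labels c(u,b) and ℓ(b) are arbitrary, subject to (M3). In a subdivision, c(b,v) is then determined by (4).

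The result is an s-tree in which the old tree is closed and retains its structure. By (4), each new value of c is a group word of length at most three in c(u,b), ℓ(b) and old values of c and ℓ.

**Lemma 4.1.** Let A be a closed subset of an s-tree B.

(a) With the induced structure, A is an s-tree.

(b) The closure of A ∪ {x} has at most |s|+2 new vertices. The closure of any n ≥ 1 vertices has size at most (|s|+2)n.

(c) B is obtained from A by a sequence of insertions.

*Proof.* Root B at a vertex o of ⋂B_i. Then γ_i(x) is the last vertex of the path [o,x] that lies in B_i. In particular, applying all the γ_i in succession to a vertex of A gives a vertex of A ∩ ⋂B_i. We may therefore assume that o ∈ A.

(a) Since A is closed under medians, it is a tree with the induced ports, two vertices being adjacent when no vertex of A lies between them. Let u, v be adjacent in A. If u,v ∈ B_i, the port of u towards v is i-marked. Conversely, if that port is i-marked, then γ_i(v) ∈ (u,v] ∩ A, so v ∈ B_i. This gives (M1).

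If ⋂B_i = {o}, the port required by (M2) is at o. Otherwise, take the port of o towards another vertex of ⋂B_i. Conditions (M3) and (4) are inherited.

(b) Let p be the vertex farthest from o among the vertices med(o,x,a), a ∈ A. Then A ∪ {x,p} ∪ {γ_i(x) : i ∈ s} is closed. Also {x} ∪ {γ_i(x) : i ∈ s} is closed. The second statement follows by induction.

(c) Suppose that A ≠ B. If some b ∉ A lies between two vertices u, v adjacent in A, choose such a b. Then γ_i(b) ∈ {b,γ_i(u),γ_i(v)}. Otherwise A is connected in B, and we choose b ∉ A adjacent to some u ∈ A. Then γ_i(b) ∈ {b,γ_i(u)}.

In either case A ∪ {b} is closed, and so is an s-tree. If b ∈ B_i, its neighbours in A ∪ {b} lie in B_i too, since otherwise γ_i would send one of them to b. With (M1), this says that A ∪ {b} is an insertion. Now iterate. ∎

### 4.3. The theory

The language has a sort for an ordered field, with constants for R₀, and a sort of vertices. It has symbols for med, the γ_i, the relations δ(u,v) = e, and the predicates "port e of v is i-marked". It also has field-valued function symbols for the entries of ℓ_i and c_i. Let L_s be the sublanguage using only the indices i ∈ s.

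The axioms T₀ say that the field is a real closed extension of R₀ and that there is a vertex. For each finite s they also include:

* **(A_s)** Any n ≥ 1 vertices lie in a set of at most (|s|+2)n vertices, closed under med and the γ_i for i ∈ s, on which the L_s-structure is that of an s-tree over the field sort.
* **(E_s)** Every insertion into such a finite s-tree, with labels over the field sort, is realized.

These are first-order schemes, since there are finitely many shapes of each size. Call a finite nonempty set of vertices *s-closed* if it is closed under med and the γ_i for i ∈ s. By Lemma 4.1, in a model of T₀ an s-closed set A is an s-tree. Moreover, any s-tree over the field sort in which A is closed embeds into the model over A.

**Lemma 4.2.** T₀ is consistent.

*Proof.* A finite part of T₀ involves only subsets t of one finite set s. Choose a countable real closed R₁ ⊆ R₀ that contains its constants and over which the groups K_t, t ⊆ s, are defined. We build a countable chain of s-trees over R₁ by insertions. Start with one vertex, with label 1 and all ports marked for all i. The union of the chain satisfies (A_t) for t ⊆ s.

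To obtain (E_t) by bookkeeping, it suffices to solve the following problem. Let B be an s-tree, let A ⊆ B be t-closed, and let a t-tree insertion of b at port e of u ∈ A be given. We must realize it after insertions into B. Lift the prescribed labels ℓ(b), c(u,b) to K_s(R₁).

Suppose first that e is free in both A and B, or occupied in both. Perform the prescribed insertion at e in B. For i ∈ s∖t, leave the free ports of b unmarked, so that (M3) imposes no further condition.

Suppose now that e is free in A but occupied in B. First insert w at e, with ℓ(w) = c(u,w) = 1, giving its free port the same marks as e. This is allowed because 1 ∈ D_i. Then insert b at that free port as in the first case, taking c(w,b) to be the prescribed value of c(u,b).

In both cases A ∪ {b} is t-closed, and it has the prescribed structure by (4). ∎

Let T be any completion of T₀. Then |T| ≤ κ.

**Lemma 4.3.** Modulo T, every L_s-formula with a free vertex variable is equivalent to a quantifier-free L_s-formula. The theory T is NIP.

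*Proof.* Consider a finite tuple containing a vertex. Its quantifier-free L_s-type is given by the shape of the s-closed set that it generates, the positions of its vertices there, and the type over R₀, in the ordered field, of the labels together with its field coordinates.

In an ω-saturated model, pairs of such tuples with the same quantifier-free type form a back-and-forth system. A field element can be added by quantifier elimination for real closed fields. By Lemma 4.1, adding a vertex reduces to finitely many insertions. For each insertion, first match the entries of ℓ(b) and c(u,b) in the field, and then apply (E_s). This proves the first assertion.

For NIP, it suffices to consider φ(x,y) with x a single variable, and to bound polynomially the number of φ-types over n values of y. Adding a dummy vertex variable to y, we may take φ quantifier-free in L_s. We use that formulas of real closed fields have polynomially many types over finite sets (NIP and the Sauer–Shelah lemma). If x is a field variable, this applies directly.

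Let x be a vertex variable. The vertices in the n parameters lie in an s-closed set A of size O(n). The closure of A ∪ {x} is obtained by at most |s|+2 insertions. There are polynomially many possibilities for the shapes of these insertions over A and the position of x. Fix one, and let ξ list the labels chosen in the insertions.

The tuple ξ has bounded length. Each value of ℓ or c on the enlarged tree is a word of bounded length in ξ and values on A. Thus each of the n instances of φ is equivalent to a field formula ψ(ξ,η). Here ψ comes from a finite list depending only on φ, and η does not depend on ξ. This again gives polynomially many types. ∎

### 4.4. The Lascar distance

Let R* be the field of ℭ, and let K* be the inverse limit of the groups K_s(R*). Taking standard parts of matrix entries gives an Aut(ℭ)-invariant homomorphism st: K* → K. It is onto by saturation. By the choice of the D_i,

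$$C^*:=\{g\in K^*:g_i\in D_i(R^*)\text{ for all }i\}=\operatorname{st}^{-1}(C).$$

Regard ℓ and c as K*-valued, and put c̄ = st ∘ c.

Let W be the set of vertices all of whose ports are i-marked for all i ∈ I. By (M1), W is closed under medians, and every γ_i is the identity on W. By (M3), ℓ(W) ⊆ C*. The extension axioms and saturation give a vertex o ∈ W with ℓ(o) = 1. They also give:

**(∗)** In a finite nonempty median-closed subset of W, one can insert a vertex b ∈ W at any port, with any choice of ports of b, any ℓ(b) ∈ C*, and any c(u,b) ∈ K*.

For x,y,z ∈ W we have

$$\bar c(x,y)\,\bar c(y,z)\,\bar c(z,x)\in C. \tag{5}$$

Indeed, by (4), the corresponding product in K* is either 1 or a conjugate of ℓ(v)^{±1}, where v = med(x,y,z).

Fix a model M of size at most |T| containing o.

**Lemma 4.4.** If v ∈ W and the tuples a, a′ have the same type over v, then Θ(a,a′).

*Proof.* We may assume that the tuples are finite. Fix Δ and α(z) in some L_s. We may assume that z includes a vertex variable and that α is quantifier-free.

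Some s-tree over R*, together with some field elements, contains a solution of α. Once the shape is fixed, this is a semialgebraic condition over R₀ on the labels and field elements. As R₀ ≺ R*, there are an s-tree Y over R₀ and a solution z₀ of α in Y ∪ R₀. By (M2) and one insertion with trivial labels, we may assume that Y has a free port marked for all i ∈ s.

Let B be an s-closed set containing v and the vertices of a and a′. Form an abstract s-tree in two steps.

1. Insert w at port 0 of v, with ℓ(w) = c(v,w) = 1 and all ports marked for all i ∈ s. Port 0 of w faces v. Port 1 carries the rest of the old edge, if there was one.
2. Join port 2 of w to the chosen port of Y, by an edge labelled 1.

Both B and Y are closed in the result. Embed it into ℭ over B. Then z₀ satisfies α in ℭ.

Let A, A′ ⊆ B be the s-closed sets generated by v and the vertices of a, a′ respectively. The sets A ∪ {w} ∪ Y and A′ ∪ {w} ∪ Y are s-closed. They are obtained from A and A′ by the same two steps, using the same labels over R₀. Since av ≡ a′v, formula (4) shows that avz₀ and a′vz₀ have the same quantifier-free L_s-type. By Lemma 4.3, z₀ witnesses θ_{Δ,α}(a,a′). ∎

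**Lemma 4.5.** If x,y ∈ W and ℓ(x) = ℓ(y) = 1, then

$$\tfrac12|\bar c(x,y)|\le d(x,y)\le\max(3,|\bar c(x,y)|).$$

*Proof.* Suppose that Θ(x,y). Then x and y have the same type over a conjugate of M, and hence over some o′ ∈ W. So c̄(o′,x) = c̄(o′,y), and (5) gives c̄(x,y) ∈ C. Applying this and (5) along a Θ-path gives the first inequality.

For the second, assume that x ≠ y. Consider first the case in which δ(x,y) = δ(y,x) and c(x,y) ∈ C*. By (∗), insert v ∈ W between x and y with

$$\delta(v,x)=1,\quad\delta(v,y)=2,\quad c(x,v)=1,\quad\ell(v)=c(x,y).$$

Then c(v,y) = 1 by (4). Insert z ∈ W at port 0 of v. We have

$$c(z,x)=c(z,v)=c(z,y),\qquad\delta(z,x)=\delta(z,y),\qquad\delta(x,z)=\delta(y,z).$$

By Lemma 4.3, x and y have the same type over z. By Lemma 4.4, d(x,y) ≤ 1.

In general, let n = max(3,|c̄(x,y)|), which we may assume is finite. Since st is onto and C* = st⁻¹(C), we can write c(x,y) = g₁⋯gₙ with g_j ∈ C*. Since n ≥ 3, there are ports e₁,…,eₙ with e₁ = δ(x,y), eₙ = δ(y,x) and e_j ≠ e_{j+1}.

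Use (∗) to insert n−1 vertices of W between x and y, each with label 1. Arrange that the j-th edge has label g_j and uses port e_j at both ends. The first case applies to each edge, so d(x,y) ≤ n. ∎

### 4.5. The presentation

Define Φ: X → K by Φ([σm]) = c̄(o,σo). This map is well defined and continuous, because o ∈ M.

It is onto. Given g ∈ K*, (∗) provides x ∈ W with ℓ(x) = 1 and c(o,x) = g, and x ≡ o by Lemma 4.3.

Let p = [σm] and q = [τm]. Then

$$d(\sigma o,\tau o)\le d(\sigma m,\tau m)\le d(\sigma o,\tau o)+1.$$

For the second inequality, move σo to τo by a product of d(σo,τo) automorphisms, each fixing a model, and apply Lemma 4.4 over τo.

By (5), the lengths of Φ(p)⁻¹Φ(q) and c̄(σo,τo) are each at most the other plus one. Lemma 4.5 and (1) now give

$$|\Phi(p)^{-1}\Phi(q)|\le 4d(p,q)+3,\qquad d(p,q)\le|\Phi(p)^{-1}\Phi(q)|+4.$$

Finally, (5) and the invariance of c̄ give Φ([στm]) ∈ Φ([σm])Φ([τm])C. Thus the graph of Φ witnesses that (K,C) presents T. This proves Theorem B. ∎

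## 5. Proofs of the corollaries

*Proof of Corollary 1.* Theorem A and Lemma 2.1 give (1)⇒(3). Suppose that the normal subgroup N is generated by a compact set. The identity, together with all conjugates of that set and of its inverse, forms a set C such that (K,C) is a compact pair and ⟨C⟩ = N. So Theorem B gives (3)⇒(2). The implication (2)⇒(1) is trivial.

For the last assertion, we recall why a σ-compact subgroup N = ⋃Qₙ of a compact metrizable group is compactly generated (cf. [FS]). Let K = U₀ ⊇ U₁ ⊇ ⋯ be a basis of closed neighbourhoods of 1. By total boundedness, choose finite Fₙ ⊆ N ∩ Uₙ with N ∩ Uₙ ⊆ Fₙ(N ∩ U_{n+1}). Put Pₙ = F₀⋯F_{n−1}, so that N ⊆ PₙUₙ. Then

$$\{1\}\cup\bigcup_n\big(F_n\cup(P_n^{-1}Q_n\cap U_n)\big)$$

is compact and generates N. ∎

*Proof of Corollary 2.* The first assertion follows in the same way, using Lemma 2.1(b) with a = m. For the second, regard ℐ as a dense σ-compact subgroup N of K = (ℤ/2)^ℕ. Since N̄ = K, Lemma 2.1(b) shows that E(K,N) is bireducible with E_L on the KP class of m. ∎

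## 6. Proof of Theorem C

We use the following known results. Here "lcsc" means locally compact and second countable.

**(F1)** If a compactly generated locally compact group has relatively compact conjugacy classes, then its commutator subgroup is relatively compact [GM]. Such a group is therefore compact-by-abelian. Hence it has polynomial growth with respect to Haar measure, as does any group containing it as an open subgroup of finite index.

**(F2)** A Borel action of an lcsc group on a standard Borel space has a Borel set Y meeting every orbit such that, for some identity neighbourhood U, we have yU ∩ Y = {y} for all y ∈ Y. The orbit relation is Borel reducible to its restriction to Y [Ke].

**(F3)** The connectedness relation of an increasing union of Borel graphs, each of uniformly polynomial growth, is hyperfinite. Indeed, each graph has finite Borel asymptotic dimension [BY]. By [CJMST, Theorem 1.10], an increasing union of locally finite Borel graphs of finite Borel asymptotic dimension is hyperfinite.

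**(F4)** A countable Borel equivalence relation is hyperfinite if and only if it is Borel reducible to E₀. The shift orbit relation of the free group F₂ on 2^{F₂} is not hyperfinite [DJK].

The next lemma is in the spirit of the Feldman–Ramsay theorem on countable sections [FR]. We give a direct proof.

**Lemma 6.1.** Let H be a σ-compact subgroup of a compact metrizable group K. If E(K,H) is essentially countable, then H has an lcsc group topology finer than the topology induced from K.

*Proof.* Let f be a Borel reduction to a countable Borel equivalence relation F on a Polish space. Let μ be the Haar probability measure of K, and put

$$\rho(g,h)=\mu\{x:f(xg)\ne f(xh)\}.$$

This is a left-invariant pseudometric on K. If ρ(g,h) < 1, then gH = hH.

*Closed ρ-balls are compact in K.* If hₙ → h, then f(xhₙ) → f(xh) in measure, by Lusin's theorem. Passing to almost everywhere convergent subsequences and applying Fatou's lemma gives ρ(g,h) ≤ liminf ρ(g,hₙ).

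*The space (H,ρ) is separable.* By the Feldman–Moore theorem, there are Borel maps tₙ such that the F-class of each y is {tₙ(y) : n ∈ ℕ}. For h ∈ H, let n_h(x) be the least n with f(xh) = tₙ(f(x)). Then ρ(g,h) = μ{n_g ≠ n_h}. The measurable maps K → ℕ form a separable space under this pseudometric.

*The ball P = {h : ρ(1,h) ≤ 1/2} is totally bounded for ρ.* Suppose instead that h₀,h₁,… ∈ P have pairwise distances greater than some ε > 0. Choose a compact set A with μ(A) > 3/4 on which f is continuous, and a Borel section s: f(A) → A. For x ∈ A, put u(x) = s(f(x))⁻¹x ∈ H.

By the previous two steps, there is a Borel set A′ ⊆ A with μ(A′) > 3/4 such that finitely many closed balls of radius ε/2 cover u(A′). Each of the sets

$$\{x:xh_j\in A',\ f(xh_j)=f(x)\}$$

has measure at least 1/4. So some x belongs to infinitely many of them. For those j, the points u(xh_j) = s(f(x))⁻¹xh_j of u(A′) have pairwise distances greater than ε. This is a contradiction.

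*The topology.* Add to ρ a compatible bi-invariant metric of K, obtaining a left-invariant metric ρ′ on H. Every sequence in P has a subsequence that is ρ-Cauchy and converges in K. By the first step, it converges for ρ′ to a point of P. So P is a compact ρ′-neighbourhood of 1. Countably many of its left translates cover H, so (H,ρ′) is locally compact and second countable.

To see that this is a group topology, it remains to check that conjugations are continuous at 1. Let B_ε be the closed ρ′-ball of radius ε < 1/2 about 1, and let g ∈ H. The set Q = gB_{ε/2}g⁻¹ is compact in K, hence ρ′-closed. Countably many left translates of Q cover H, because this holds for B_{ε/2}. By the Baire category theorem, Q has nonempty interior. Therefore gB_εg⁻¹ ⊇ Q⁻¹Q is a neighbourhood of 1. ∎

*Proof of Theorem C.* Choose a countable model M containing a. By Theorem A, some pair (K,C) with K metrizable presents T over M, via a set Z. Let N = ⟨C⟩, and let H be the preimage in K of the stabilizer of a/E_L.

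The set X_a = {[σm] : σa = a} is closed in X. Let A ⊆ K be its compact image under the relation Z. An automorphism preserving a/E_L is a product of a Lascar strong automorphism and one fixing a. Hence H = NA. So H is σ-compact, and it is dense in the compact group K₁ = N̄H = N̄A.

By the hypothesis and Lemma 2.1, E(K₁,H) is essentially countable. Give H the lcsc topology of Lemma 6.1. From now on, topological terms for subsets of H refer to this topology. Let B be the closure of N in H.

*Step 1: H/B is compact.* Apply Theorem A to the theory T_a in which a is named. We obtain a compact metrizable group K′ and a presentation Z′ ⊆ X_a × K′. The composite homomorphism

$$K'\to\operatorname{Gal}(T_a)\to\operatorname{Gal}(T)\cong K/N$$

has image H/N. Borel sections of Z′ → K′ and Z → X give a Borel lift K′ → K of this homomorphism, with values in H. The lift is also Borel as a map into H, because open subsets of H are σ-compact. So K′ → H/B is a surjective Borel homomorphism of Polish groups. It is therefore continuous, and H/B is compact.

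Choose increasing compact symmetric neighbourhoods Q_j of 1 in H, with union H and with Q₀B = H.

*Step 2: every n ∈ N has a relatively compact conjugacy class in H.* Since N is normal in K, the closed sets {k ∈ K₁ : knk⁻¹ ∈ Q_j} cover K₁. By the Baire category theorem, one of them, with index j say, contains a nonempty open set U ⊆ K₁. Since H is dense in K₁, finitely many translates hU with h ∈ H cover K₁. The conjugacy class of n lies in the corresponding finite union of the compact sets hQ_jh⁻¹.

*Step 3: the open subgroup H_j = ⟨Q_j⟩ has polynomial growth.* On the compact set Q_j³, the topologies of H and K agree. So there is a closed conjugation-invariant neighbourhood O of 1 in K with O ∩ Q_j³ ⊆ Q_j. Then O ∩ Q_j is a compact neighbourhood of 1 in H. It is invariant under conjugation by Q_j, and hence by H_j.

It follows that the elements of H_j with relatively compact H_j-conjugacy class form an open, hence closed, subgroup F. By Step 2, F contains N ∩ H_j, and so it contains B ∩ H_j. Since H_j/(B ∩ H_j) ≅ H/B is compact, F has finite index in H_j. In particular, F is compactly generated, and (F1) applies.

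*Step 4: hyperfiniteness.* Apply (F2) to the action of H on K by right translation, obtaining Y and U. Let Γ_j be the Borel graph on Y that joins distinct y, y′ when y⁻¹y′ ∈ Q_j.

Choose a compact identity neighbourhood V ⊆ Q₀ with VV⁻¹ ⊆ U. As y′ ranges over the Γ_j-ball of radius n about y, the sets y⁻¹y′V are disjoint subsets of Q_j^{n+1}. So that ball has at most λ(Q_j^{n+1})/λ(V) elements, where λ is a left Haar measure on H. By Step 3, Γ_j has uniformly polynomial growth.

The union of the Γ_j generates E(K,H) on Y. By (F2)–(F4), E(K,H) is Borel reducible to E₀. By Lemma 2.1, so is E_L on tp(a).

Finally, the shift orbit relation of F₂ on 2^{F₂} is K_σ and has countable classes. By (F4) it is not Borel reducible to E₀, so it is non-smooth. By what we have proved, it is not Borel bireducible with E_L on any KP class of any countable theory. This refutes Conjecture 2 of [KPS]. ∎
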